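\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\triv}{\mathrm{triv}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Fr}{Fr}

\begin{document}

\title[Cherednik algebras of symmetric groups at special parameters]{Representations of Rational Cherednik Algebras of Symmetric Groups at Special Parameters in Every Positive Characteristic}
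\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the rational Cherednik algebra $H_{1,c}(S_n)$ in characteristic $p$ at the special parameters $c\in\F_p$. Its irreducible representations are shown to satisfy an analogue of Steinberg's tensor product theorem, in which the denominator of a Farey neighbour of $c/p$ takes the place of the characteristic. From this we obtain closed formulas for the character and the dimension of the irreducible representation with trivial lowest weight, for all $n$, all $p$ and all $c\in\F_p$. The modular case $p\le n$ is included.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Bbbk$ be an algebraically closed field of characteristic $p$, and let $G\subseteq GL(\mathfrak h)$ be a finite reflection group. The rational Cherednik algebra $H_{t,c}(G,\mathfrak h)$ has one irreducible lowest weight module $L_{t,c}(\tau)$ for each irreducible representation $\tau$ of $G$. These modules are finite dimensional, and the basic problem is to find their characters. Balagovi\'c and Chen \cite{BC} set up the theory and computed the characters of $L_{t,c}(\triv)$ for general and special linear groups over finite fields.

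For the symmetric group the problem has two parts. When $t=0$ and $c\neq0$, or when $t=1$ and $c\notin\F_p$, the characters do not depend on $c$ \cite{Lian}. They were found for $p>n$ by Devadas and Sam \cite{DSam}. For $p\le n$, the Hilbert series of $L_{t,c}(\triv)$ is the subject of a conjecture of Etingof and Rains; see \cite{DSun,CK}. This paper is about the other part, $t=1$ and $c\in\F_p$, where the answer depends on $c$. Lian \cite{Lian} determined $L_{1,c}(\triv)$ for $c=0$ and $c=1/n$, and the case $n=3$ was begun by him and completed by Balagovi\'c and Barnes \cite{BB}.

We determine the character of $L_{1,c}(\triv)$ for all $n$, $p$ and $c\in\F_p$ (Theorem \ref{triv}). The answer is given by a Euclidean algorithm. Regard $c\ne0$ as an integer with $0<c<p$, and put $n_1=n$. While $n_i>0$, let $a_i/b_i$ be the largest reduced fraction smaller than $c/p$ with $1\le b_i\le n_i$, and set
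\begin{equation}\label{euclid}
m_i=b_ic-a_ip,\qquad n_i=k_ib_i+n_{i+1},\qquad 0\le n_{i+1}<b_i .
\end{equation}
The character is a product of explicit operators on symmetric functions, one for each step. In particular, unless $(n,c)=(p,1)$,
\begin{equation}\label{dimformula}
\dim L_{1,c}(\triv)=n!\,\prod_i\ [y^{k_i}]\exp\Big(p\sum_{l\ge1}\frac{(lm_i)^{lb_i-1}}{(lb_i)!}\,y^l\Big),
\end{equation}
where $[y^k]$ denotes the coefficient of $y^k$. In the excluded case the dimension is $p^{p+1}$.

This follows from a result about general lowest weights (Theorem \ref{main}). Put $b=b_1$ and write a $p$-regular partition of $n$ as $\lambda=\mu+b\nu$, with $\mu$ $b$-restricted. Then the irreducible character with lowest weight $\lambda$ factors into the irreducible character with lowest weight $\mu$ and a twist of the irreducible character of the general linear group with highest weight $\nu$.

The closest earlier work is that of Bezrukavnikov and Losev \cite{BL}. They reduce the Heisenberg functors of Shan and Vasserot \cite{SV} modulo a sufficiently large prime, describe their effect on irreducible modules, and obtain character formulas. For $p\gg n$ the tensor product theorem should be credited to them. What is new here is that it holds for every $p$, with a direct proof, and so settles the trivial lowest weight at all special parameters.

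We work with a category of matrices indexed by configurations of points on a circle. It is a form of the cylindrical KLR categories which Webster attached to Cherednik algebras and Coulomb branches \cite{W1,W2}, with the splits and merges of \cite{SW}. We define it by conditions on poles in the manner of \cite{GKV} and prove what we need about it. The main step is to construct a Frobenius functor on this category over the integers, by restricting matrix entries to a locus given by wheel conditions of the kind studied in \cite{FJMM}.

The paper is organized as follows. Section \ref{defs} recalls facts about the Cherednik algebra and introduces the category. Section \ref{chars} studies characters of its modules and compares them with characters of Cherednik modules. Section \ref{tensor} proves the tensor product theorem, and Section \ref{trivsec} applies it to the trivial lowest weight.

\section{Definitions and basic properties}\label{defs}

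\subsection{Notation}

Throughout, $c$ is an integer with $0<c<p$. For $\xi\in\R^n$ we put $|\xi|=\sum_i\xi_i$. The sign $\doteq$ means equality up to a power of the grading variable.

The box in row $i$ and column $j$ has content $\ct(\square)=j-i$, and $\ct(\lambda)$ is the sum of the contents of a partition $\lambda$. If $\lambda'\lhd\lambda$ in the dominance order, then $\ct(\lambda')<\ct(\lambda)$. A partition $\mu$ is \emph{$b$-restricted} if $\mu_i-\mu_{i+1}<b$ for all $i$. Every partition is uniquely of the form $\mu+b\nu$ with $\mu$ $b$-restricted.

Let $S^\lambda$ be the Specht module over $\Bbbk$, so that $S^{(n)}=\triv$. The irreducible $\Bbbk S_n$-modules are the $D^\lambda$ with $\lambda$ $p$-regular. The module $D^\lambda$ occurs once in $S^\lambda$, and it occurs in $S^{\lambda'}$ only if $\lambda'\unlhd\lambda$ \cite{James}.

Let $\Lambda$ be the ring of symmetric functions over $\mathbb Q$, with Schur functions $s_\lambda$, complete functions $h_k$ and power sums $\pp_l$. For $g\in\Lambda$, let $g^{(b,q)}$ be the result of the substitution
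$$\pp_l\mapsto(1-q^l)\,\pp_{lb}.$$
For $e\in\mathbb Q$ define the operator $\nabla^e$ by $\nabla^es_\lambda=z^{e\ct(\lambda)}s_\lambda$. Let $\ell_\nu\in\Lambda$ be the character of the irreducible polynomial representation of $GL_N(\Bbbk)$, $N\ge|\nu|$, with highest weight $\nu$. Then $\ell_\nu=s_\nu$ if $|\nu|<p$, and $\ell_{(p)}=\pp_p$.

\subsection{Rational Cherednik algebras}

The algebra $H=H_{1,c}(S_n,\Bbbk^n)$ is generated by $S_n$, commuting elements $x_i$ and commuting elements $y_i$. Both families are permuted by $S_n$, and
$$[y_i,x_j]=c\,s_{ij}\quad(i\ne j),\qquad [y_i,x_i]=1-c\sum_{j\ne i}s_{ij}.$$
It is graded by $\deg x_i=1$, $\deg y_i=-1$. For a $\Bbbk S_n$-module $\tau$, let $M(\tau)=\Bbbk[x]\otimes\tau$ be the Verma module. If $\tau$ is irreducible, then $M(\tau)$ has a unique irreducible graded quotient $L(\tau)=L_{1,c}(\tau)$. Up to shifts, these are exactly the irreducible finite dimensional graded modules \cite[Section 2]{BC}.

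The character of a graded module is $\chi_M=\sum_i[M_i]z^i$, with coefficients in the Grothendieck group of $\Bbbk S_n$. For $g=\sum_{\lambda\vdash n}g_\lambda(z)s_\lambda$ we put
$$\chi(g)=\sum_\lambda g_\lambda(z)\,\chi_{M(S^\lambda)}.$$
The corresponding Hilbert series is $\sum_\lambda g_\lambda(z)\dim S^\lambda/(1-z)^n$. If $n<p$, there is a unique $g$ with $\chi(g)=\chi_{L(\tau)}$, and we call it $[L(\tau)]$. For $n=0$ it is $1$.

Put $s_i=s_{i,i+1}$ and
$$u_i=x_iy_i-c\sum_{j<i}s_{ij},\qquad \rho_+=x_1s_1\cdots s_{n-1},\qquad \rho_-=s_{n-1}\cdots s_1y_1 .$$
The $u_i$ commute, and their joint generalized eigenvalues are called \emph{weights}. Let $W=W_n=\Z^n\rtimes S_n$, where $(\beta,\sigma)$ acts on vectors by $\xi\mapsto\sigma\xi+\beta$. Write $\sigma_i\in W$ for the simple transpositions, and define $\pi\in W$ by $\pi\xi=(\xi_n+1,\xi_1,\dots,\xi_{n-1})$. We use three standard facts.

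\begin{itemize}
\item[(H1)] There is an embedding $H\to\Bbbk(u_1,\dots,u_n)\rtimes W$ with
$$u_i\mapsto u_i,\qquad s_i\mapsto\sigma_i+\frac{c}{u_i-u_{i+1}}(1-\sigma_i),\qquad\rho_+\mapsto\pi,\qquad\rho_-\mapsto\pi^{-1}u_1 .$$
\item[(H2)] The weights of $M(S^\lambda)$ in degree $e$, with multiplicity, are the vectors $(N_i-c\ct(\square_i))_i$. Here $N\in\Z_{\ge0}^n$ has $|N|=e$, and $\square_1,\dots,\square_n$ is a numbering of the boxes of $\lambda$ such that the pairs $(N_i,i)$ increase lexicographically along rows and columns.
\item[(H3)] The class of a finite dimensional module over the degenerate affine Hecke algebra $\langle S_n,u_1,\dots,u_n\rangle$ in the Grothendieck group is determined by its weights.
\end{itemize}

Fact (H1) is the embedding into the degenerate double affine Hecke algebra $H[x_1^{-1},\dots,x_n^{-1}]$, followed by the usual realization of that algebra; see \cite{Suzuki} and \cite[Section 3]{GSV}. The relations hold over $\Z[c]$. The map is injective in any characteristic, because the group generated by the $s_i$ and $\rho_+$ spans the localized algebra over $\Bbbk[u]$ and has triangular image. Fact (H2) is the reduction modulo $p$ of \cite[Theorem 5.1]{Griffeth}; see also \cite{GSV}. Fact (H3) is \cite[Theorem 5.3.1]{Kleshchev}.

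\subsection{The category $\A_\theta(n)$}

Let $P=\Z[\hbar,\kappa,v_1,\dots,v_n]$. The group $W$ acts on $P$: permutations permute the $v_i$, and the translation by $\beta$ sends $v_i$ to $v_i-\beta_i\hbar$. For $i\ne j$ and $N\in\Z$ we consider the linear forms
$$v_j-v_i+N\hbar\quad(\text{\emph{roots}}),\qquad v_j-v_i+\kappa+N\hbar\ \text{ and }\ N\hbar-v_i\quad(\text{\emph{arrows}}).$$
A root $\alpha$ has a reflection $s_\alpha\in W$ and an operator $\partial_\alpha=\alpha^{-1}(1-s_\alpha)$ on $P$.

Fix $\theta\in\R$. We evaluate forms at $\xi\in\R^n$ by putting $\hbar=1$, $\kappa=\theta$, $v=\xi$. The zero sets of roots and arrows divide $\R^n$ into facets. The open facets are \emph{chambers}, and their points are \emph{generic}. Two points are \emph{incident} if one lies in the closure of the facet of the other. Put
$$R(\xi',\xi)=\prod_{\substack{\phi\text{ arrow}\\ \phi(\xi)<0\le\phi(\xi')}}\phi,\qquad\qquad K(\xi',\xi)=R(\xi',\xi)\Big/\prod_{\substack{\alpha\text{ root}\\ \alpha(\xi)<0\le\alpha(\xi')}}\alpha .$$

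\begin{defn}
The objects of $\A_\theta(n)$ are the $W$-orbits in $\R^n$, or equivalently the multisets of $n$ points of $\R/\Z$. A morphism $O\to O'$ is a matrix $T(\xi',\xi)$, indexed by $O'\times O$, with finitely many nonzero entries in each row, such that
\begin{itemize}
\item[(i)] $T(\xi',\xi)\in R(\xi',\xi)\cdot P[\alpha^{-1}:\alpha\text{ a root}]$;
\item[(ii)] $T(w\xi',w\xi)=w\,T(\xi',\xi)$ for $w\in W$;
\item[(iii)] $\sum_\xi T(\xi',\xi)f(\xi)\in P$ for every $W$-equivariant function $f:O\to P$.
\end{itemize}
Composition is the matrix product. It preserves (i) because $R(\xi'',\xi)$ divides $R(\xi'',\xi')R(\xi',\xi)$.
\end{defn}

By the independence of distinct field embeddings, $T$ is determined by its action on equivariant functions. The \emph{length} of a pair $(\xi',\xi)$ is the Euclidean distance between its points. Its stabilizer $W_{\xi',\xi}=W_{\xi'}\cap W_\xi$ is generated by reflections and is conjugate to a Young subgroup. Only finitely many orbits in $O'\times O$ have length below a given bound.

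Let $\xi'$ and $\xi$ be incident and let $g\in P^{W_{\xi',\xi}}$. The equivariant matrix supported on the orbit of $(\xi',\xi)$, with entry $gK(\xi',\xi)$ there, is a morphism, which we call \emph{elementary}. Indeed, if $\xi$ is in the closure of the facet of $\xi'$, then $K(\xi',\xi)=1$. In the other case the sum in (iii) is $W_{\xi'}$-invariant and has at most simple poles, all along roots of $W_{\xi'}$, so it is a polynomial.

For generic $\xi,\xi'$ we also write $T$ as the element $\sum_wT(\xi',w\xi)w$ of $\Frac(P)\rtimes W$. If $\theta\notin\Z$, the product of the two elementary morphisms with $g=1$ which cross a wall is then $R(\xi',\xi)$ for an arrow, and $\pm\partial_\alpha$ for a root $\alpha$. We call these \emph{crossings}.

\begin{prop}\label{basis}
\begin{itemize}
\item[a)] For every pair $(\xi',\xi)$ and $g\in P^{W_{\xi',\xi}}$ there is a product $T_{\xi',\xi,g}$ of elementary morphisms with entry $gK(\xi',\xi)$ at $(\xi',\xi)$, whose support outside the orbit of this pair consists of shorter pairs. For generic points and $\theta\notin\Z$, one can take $g$ followed by the crossings along any gallery which meets no hyperplane twice.
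\item[b)] If $(\xi',\xi)$ has maximal length in the support of a morphism $T$, then $T(\xi',\xi)\in K(\xi',\xi)P^{W_{\xi',\xi}}$.
\item[c)] The $T_{\xi',\xi,g}$ form a $\Z[\hbar,\kappa]$-basis of $\Hom(O,O')$, when $(\xi',\xi)$ runs over representatives of the orbits and $g$ over a basis of $P^{W_{\xi',\xi}}$.
\end{itemize}
\end{prop}

\begin{proof}
a) We may assume $\xi\ne\xi'$. Cut the segment at points $\xi=\xi^0,\dots,\xi^l=\xi'$ so that each open piece lies in one facet. The points of these pieces have stabilizer $G=W_{\xi',\xi}$. Compose the elementary morphisms from $\xi^{i-1}$ to the midpoint of the piece and from there to $\xi^i$, using the polynomial $g$ once and $1$ elsewhere. Row $\xi'$ of the product is a sum over coset representatives $w_i\in W_{\xi^i}/G$, and the corresponding term lies in column $w_l\cdots w_1\xi$. This point is joined to $\xi'$ by the broken line
$$\xi^l,\quad w_l\xi^{l-1},\quad w_lw_{l-1}\xi^{l-2},\quad\dots,$$
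which has the same length as the segment. It is straight only if $w_1,\dots,w_{l-1}\in G$. The term with all $w_i\in G$ is $g\prod_iK(\xi^i,\xi^{i-1})=gK(\xi',\xi)$, since linear functions are monotone on a segment.

For a gallery, the same product gives the entry at $(\xi',\xi)$. The roots crossed give a reduced word, and the other terms correspond to its proper subwords. They are smaller in the Bruhat order based at the alcove of $\xi'$. Hence their columns are obtained from $\xi$ by successive reflections towards $\xi'$, and are closer to $\xi'$.

b) Let $\alpha$ be a root. Choose a very general complex point $Q$ of the hyperplane $\alpha=0$ in $\operatorname{Spec}P$, and measure orders of poles along $\alpha$ on a general line through $Q$. The stabilizer of $Q$ is $\{1,s_\alpha\}$. By (iii), the sum $\sum_{w\in W/W_\xi}T(\xi',w\xi)\,wf$ is regular for all $f\in(P\otimes\mathbb C)^{W_\xi}$. The point $w^{-1}Q$ lies in $W_\xi Q$ only if $w\xi\in\{\xi,s_\alpha\xi\}$. We make all other terms regular by taking $f$ to vanish to high order at the corresponding points $w^{-1}Q$.

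If $s_\alpha\xi=\xi$ or $T(\xi',s_\alpha\xi)=0$, the choice $f(Q)\neq0$ shows that $T(\xi',\xi)$ has no pole along $\alpha$. Otherwise the $W_\xi$-orbit of $Q$ is free, so $f$ can agree to high order at $Q$ with $1$ or with $\alpha$. Then
$$T(\xi',\xi)+T(\xi',s_\alpha\xi)\quad\text{and}\quad\alpha\big(T(\xi',\xi)-T(\xi',s_\alpha\xi)\big)$$
have no pole, so the pole of $T(\xi',\xi)$ is at most simple.

If $\alpha(\xi)<0$ and $\alpha(\xi')<0$, then $(\xi',s_\alpha\xi)$ is longer than $(\xi',\xi)$, and its entry is zero. Thus the denominator of $K(\xi',\xi)$ clears all poles of $T(\xi',\xi)$. Arrows are coprime to roots, so (i) gives $T(\xi',\xi)\in K(\xi',\xi)P$. Invariance follows from (ii).

c) This follows from a) and b) by induction on the length.
\end{proof}

Roots and arrows stay nonzero under base change from $\Z[\hbar,\kappa]$ to any domain. Since the basis is triangular, morphisms are still determined by their matrices after such a base change, and b) still holds.

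\subsection{Modules}

We say that $T$ has degree $e$ if it is supported on pairs with $|\xi'|-|\xi|=e$. Change the base to $\Bbbk$ by $\hbar=\kappa=0$. The symmetric polynomials in $v$ then become central.

\begin{defn}
A \emph{module} over $\A_\theta(n)$, or over a full subcategory, is a graded $\Bbbk$-linear functor $M$ from this base change to finite dimensional $\R$-graded vector spaces, such that $M(W\xi)$ lies in degrees $|\xi|+\Z$ and symmetric polynomials without constant term act nilpotently. We write $M_\xi$ for the part of $M(W\xi)$ of degree $|\xi|$.
\end{defn}

Let $a/b<a'/b'$ be consecutive Farey fractions of order $n$, that is, consecutive reduced fractions in $[0,1]$ with denominators at most $n$. Let $I=(a/b,a'/b')$. Call $(\xi,\theta)$ and $(\tilde\xi,\tilde\theta)$ \emph{twins} if the same roots vanish and the same arrows are nonnegative at them. Replacing points by twins does not change the spaces of morphisms. It shifts degrees by constants, in such a way that $M_\xi$ corresponds to $M_{\tilde\xi}$.

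\begin{lemma}\label{twins}
\begin{itemize}
\item[a)] If $a/b\le\theta<a'/b'$ and $\tilde\theta\in I$, then $(\xi,\theta)$ has a twin $(\tilde\xi,\tilde\theta)$ at which no arrow vanishes. So the categories $\A_\theta(n)$, $\theta\in I$, are equivalent to a single category $\A_I(n)$, which contains $\A_{a/b}(n)$ as a full subcategory.
\item[b)] If no arrow vanishes at $\xi$, and $\xi^+$ is a nearby generic point, then $W\xi^+$ is a direct sum of $\#W_\xi$ copies of $W\xi$, and $\dim M_{\xi^+}=\#W_\xi\cdot\dim M_\xi$.
\item[c)] An irreducible module over a full subcategory of $\A_I(n)$ is the restriction of an irreducible $\A_I(n)$-module.
\end{itemize}
\end{lemma}

\begin{proof}
a) Increase $\theta$ slightly and subtract a small positive multiple of $(1,\dots,1)$ from $\xi$. This gives a twin with parameter in $I$ at which no arrow vanishes. With the convention $\xi_0=0$, its facet is defined by finitely many conditions $\xi_j-\xi_i+N=0$ and $\xi_j-\xi_i+e\theta+N>0$. Here $e\in\{0,\pm1\}$, and $e=0$ if $ij=0$. A system of difference constraints is solvable if and only if the sum of the constraints around each simple cycle holds. These sums compare a number $j\theta+N$, $|j|\le n$, with zero, and the outcome is constant on $I$.

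b) The ring $P$ is free of rank $\#W_\xi$ over $P^{W_\xi}$. The elementary morphisms between $\xi$ and $\xi^+$ with $g=1$ act as the inclusion and, up to sign, the Demazure operator of the longest element. That operator defines a perfect pairing, and dual bases give the decomposition.

c) Let $N$ be the module, with $N(O)\ne0$. As usual, the extension is the quotient of $\Hom(O,-)\otimes_{\End(O)}N(O)$ by its largest submodule vanishing at $O$. It remains to check that $\Hom(O,O')$ is finitely generated over $\End(O)$. By a) and b) we may assume that both orbits are generic. Fix $\xi'\in O'$. The set of hyperplanes separating $\xi\in O$ from $\xi'$ is described by one integer for each of the finitely many parallel classes. By Dickson's lemma, there is a finite set $O_0\subset O$ such that each of these sets contains the one for some $\xi^0\in O_0$. Then some gallery from $\xi$ to $\xi'$ passes through $\xi^0$ and meets no hyperplane twice. By Proposition \ref{basis}, the $T_{\xi',\xi^0,1}$ with $\xi^0\in O_0$ are generators.
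\end{proof}

\section{Characters}\label{chars}

\subsection{Definition and basic properties}

Take variables $X_t$, $t\in\R/\Z$, and put $X_{W\xi}=\prod_iX_{\xi_i}$. The character of a module is
$$\ch M=\sum_{O}\sum_e\dim M(O)_e\,q^eX_O .$$
For a series $F$ of this form, let $F(\xi)$ be the coefficient of $q^{|\xi|}X_{W\xi}$. Thus $(\ch M)(\xi)=\dim M_\xi$.

For $\lambda\vdash n$, index the coordinates by the boxes of $\lambda$. Let $C_\lambda$ be the set of $\xi$ for which the numbers $\xi_\square+\theta\ct(\square)$ form a semistandard tableau with positive real entries, and put
$$f_\lambda=\sum_{\xi\in C_\lambda}q^{|\xi|}X_{W\xi}.$$
The cone $C_\lambda$ is defined by signs of arrows. The arrow $-v_\square$ of the corner box is negative. For adjacent boxes with $\ct(\square')=\ct(\square)+1$, the arrow $v_{\square'}-v_\square+\kappa$ is nonnegative if they lie in one row, and negative if they lie in one column. Therefore, for $d\in\Z$, the number $(q^df_\lambda)(\xi)$ is the same at twins, and it satisfies the numerical relation of Lemma \ref{twins}\,b).

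The apex of $C_\lambda$ is $(-\theta\ct(\square))_\square$. It is the only point of the closure at which $|\xi|$ is minimal. We call $d-\theta\ct(\lambda)$ the \emph{height} of $(\lambda,d)$.

The next lemma is the Serre relation. For modules, its proof is the usual one \cite{KL}.

\begin{lemma}\label{serre}
Let $\phi_1,\phi_2$ be arrows exchanged by the reflection in the root $\alpha=\phi_1-\phi_2$. Let $\xi_{--},\xi_{+-},\xi_{++}$ be generic points at which they have the indicated signs. Assume that for every other arrow $\phi$, the forms $\phi$ and $s_\alpha\phi$ have one and the same sign at all three points. If $F=\ch M$ or $F=q^df_\lambda$, then
$$2F(\xi_{+-})=F(\xi_{--})+F(\xi_{++}).$$
\end{lemma}

\begin{proof}
The operator $\partial=\partial_\alpha$ is an endomorphism at $\xi_{--}$ and at $\xi_{++}$. We have
$$\phi_1\partial-\partial\phi_2=1,\qquad\partial\phi_1\partial=-\partial\phi_2\partial=\partial,\qquad\partial^2=\partial\phi_1\phi_2\partial=0 .$$
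So $e\mapsto(\partial e,-\partial\phi_2e)$ is an isomorphism $M_{\xi_{+-}}\to\partial M_{\xi_{--}}\oplus\partial M_{\xi_{++}}$, with inverse $(e',e'')\mapsto\phi_1e'+e''$. The same formulas give $M_\xi\cong(\partial M_\xi)^{\oplus2}$ for $\xi=\xi_{--},\xi_{++}$. This proves the relation for $\ch M$.

Put $\xi_{-+}=s_\alpha\xi_{+-}$, and let $\mathbf 1$ be the indicator function of $C_\lambda$. For $q^df_\lambda$ it suffices to show that, for all $w\in W$,
$$\mathbf 1(w\xi_{+-})+\mathbf 1(w\xi_{-+})=\mathbf 1(w\xi_{--})+\mathbf 1(w\xi_{++}).$$
This is clear unless both $w\phi_1$ and $w\phi_2$ are defining arrows of $C_\lambda$. In that case they join one box of a $2\times2$ square to the two boxes on its diagonal. The arrows joining the fourth box to these two are exchanged by $ws_\alpha w^{-1}$, so they have equal signs at the four points. On $C_\lambda$ they have opposite signs, so all four terms vanish.
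\end{proof}

\subsection{Standard expansions and leading terms}

The use of an extremal weight below follows \cite{W1}.

\begin{prop}\label{expand}
Let $M$ be an $\A_I(n)$-module.
\begin{itemize}
\item[a)] There are unique integers $a_{\lambda,d}$, zero for $d\ll0$, such that $\ch M=\sum a_{\lambda,d}\,q^df_\lambda$ for all $a/b\le\theta<a'/b'$.
\item[b)] If $M$ is irreducible, there is a pair $(\lambda,d)$ with $a_{\lambda,d}=1$ and $\ch M\le q^df_\lambda$ coefficientwise. For every irrational $\theta\in I$, all other pairs in the expansion have greater height.
\end{itemize}
\end{prop}

We call the pair in b) the \emph{leading term} of $M$.

\begin{proof}
By Lemma \ref{twins}, it suffices to prove the expansion and the inequality at generic points for one irrational $\theta\in I$.

a) Let $F\ne0$ be the difference of $\ch M$ and a finite integer combination of the $q^df_\lambda$. The function $F(\xi)$ is constant on chambers, which are bounded polytopes, and $|\xi|$ is bounded below on its support. There are finitely many vertices modulo $\Z^n$. So $|\xi|$ attains its minimum on the closure of the support at a vertex $\xi^*$.

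Each coordinate $\xi_i^*$ lies in $\Z-j_i\theta$ for a unique integer $j_i$, its \emph{colour}. Write nearby points as $\xi^*+\eta$. The hyperplanes through $\xi^*$ are $\eta_i=\eta_l$ for $|j_i-j_l|\le1$, and $\eta_i=0$ for $j_i=0$. List $0,\eta_1,\dots,\eta_n$ in increasing order, and replace $0$ by the letter $*$ and $\eta_i$ by $j_i$. The value $F(\xi^*+\eta)$ depends only on the resulting word. Say that $j$ is linked to $j\pm1$, and that $*$ is linked to $0$. Then $F$ is unchanged by exchanging adjacent letters which are not linked. If a letter $l$ is linked to a colour $j$, Lemma \ref{serre} gives
$$2F(\cdots jlj\cdots)=F(\cdots jjl\cdots)+F(\cdots ljj\cdots).$$

A word which does not begin with $*$ is realized by some $\eta$ with $|\eta|<0$, so $F$ vanishes on it. Hence $F$ also vanishes on words beginning with $*j$ for $j\ne0$, or with $*00$. These conditions and the Serre relations are the standard presentation of the fundamental representation of $\mathfrak{sl}_\infty$. It has a basis indexed by partitions, and the letter $j$ adds a box of content $j$. A partition is determined by its multiset of contents. So the colours are the contents of a partition $\lambda$, the function $F$ is constant on the words consisting of $*$ followed by the content sequence of a standard tableau of shape $\lambda$, and it is zero on all other words.

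This says that near $\xi^*$ the function $F$ is an integer multiple of some $q^df_\lambda$ of height $|\xi^*|$. Subtract this multiple. The orbit of $\xi^*$ at this height disappears from the closure of the support, and no new point of this or smaller height appears. There are finitely many such orbits in each bounded range of heights, so iteration gives the expansion. A term of least height in any expansion is detected near its apex, and this gives uniqueness.

b) Let $(\lambda,d)$ be a term of least height, and shift the grading so that $d=0$. Any two boxes whose contents differ by at most $1$ are comparable in the order of the diagram. So near its apex $C_\lambda$ contains a single chamber. Let $\xi$ be a point of this chamber; then $M_\xi\ne0$.

Crossing a wall $\phi$ of $C_\lambda$ from this chamber either moves $*$ from the first place or changes the subword in two linked colours. All standard tableaux of shape $\lambda$ give the same such subword. So $M_{\xi''}=0$ for $\xi''$ in the chamber on the other side. Crossing and returning is multiplication by $\phi$, which therefore kills $M_\xi$. At $\hbar=\kappa=0$ these walls span all linear forms in $v$, so every $v_i$ kills $M_\xi$.

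If $\xi'\notin C_\lambda$ is generic, a minimal gallery from $\xi$ to $\xi'$ can begin by crossing a wall of $C_\lambda$. The corresponding basis element kills $M_\xi$. Any nonzero vector of $M_\xi$ generates $M$. So by Proposition \ref{basis}, for every generic $\xi'$ the space $M_{\xi'}$ is spanned by one vector for each point of $W\xi'\cap C_\lambda$ with coordinate sum $|\xi'|$. Thus $\ch M\le f_\lambda$ and $a_{\lambda,0}=1$. The inequality passes to twins. For any irrational $\theta\in I$, it forces a term of least height to be $(\lambda,0)$.
\end{proof}

\subsection{Comparison with the Cherednik algebra}

From now on, $a/b$ is the largest fraction smaller than $c/p$ with denominator at most $n$. Thus $a/b<c/p\le a'/b'$. A generic point for $\theta=c/p$ is its own twin for slightly smaller $\theta$. So the generic objects of $\A_{c/p}(n)$ form a full subcategory of $\A_I(n)$.

\begin{prop}\label{compare}
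\begin{itemize}
\item[a)] Let $M$ be an irreducible $\A_I(n)$-module, with $\ch M=\sum a_{\lambda',d'}\,q^{d'}f_{\lambda'}$ and leading term $(\lambda,d)$. If $\lambda$ is $p$-regular, then
$$\chi_{L(D^\lambda)}\doteq\chi\Big(\sum a_{\lambda',d'}\,z^{pd'-c\ct(\lambda')}s_{\lambda'}\Big).$$
\item[b)] If $n<p$, every $(\lambda,0)$ with $\lambda\vdash n$ is the leading term of an irreducible module.
\end{itemize}
\end{prop}

\begin{proof}
Take $\theta=c/p$. The symmetric polynomials in the $u_i^p-u_i$ are $W$-invariant, hence central in $H$ by (H1). Extend scalars to the completion of this central subalgebra at the origin, and call the result $\widehat H$. Put $\Gamma=\{0,\dots,p-1\}^n$. Then $\Bbbk[u]$ becomes $\prod_{\gamma\in\Gamma}\Bbbk[[v]]$, with $u_i=\gamma_i+v_i$ on the factor with idempotent $1_\gamma$. By (H1) and flatness, $\widehat H$ embeds in the algebra of $\Gamma\times\Gamma$ matrices over $\Frac(\Bbbk[[v]])\rtimes W$, where translations act trivially on $v$. Explicitly, if $\gamma'\equiv\sigma\gamma+\beta\pmod p$, then $1_{\gamma'}(\beta,\sigma)1_\gamma$ corresponds to the element $((\gamma'-\sigma\gamma-\beta)/p,\sigma)$ in position $(\gamma',\gamma)$.

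For $\gamma\in\Z^n$ define a generic point by
$$\xi(\gamma)_i=\frac1p\Big(\gamma_i+\frac{2i-1}{2n}\Big).$$
The same matrix algebra contains the algebra $\widehat A$ obtained from $\bigoplus_{\gamma,\gamma'\in\Gamma}\Hom(W\xi(\gamma),W\xi(\gamma'))$ by extending scalars to $\Bbbk[[v]]$. We claim that $\widehat H=\widehat A$.

The hyperplanes $p\xi_i\in\Z$ and $p(\xi_i-\xi_j)\in\Z$ refine our arrangement into simplices. Each simplex contains exactly one permutation of a point $\xi(\gamma)$. The neighbours of $\xi(\gamma)$ are the points $\sigma_i\xi(\sigma_i\gamma)$ and the points $\xi(\gamma)\pm\frac1{np}(1,\dots,1)$, which are cyclic permutations of $\xi(\pi^{\pm1}\gamma)$. By Proposition \ref{basis}, $\widehat A$ is generated over $\prod_\gamma\Bbbk[[v]]$ by the passages to these neighbours, each followed by the element of $W$ which returns to a base point. We compare them with the generators of $H$.
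\begin{itemize}
\item The element $\rho_+1_\gamma$ is the passage in the direction $(1,\dots,1)$.
\item Up to a unit, $\rho_-1_\gamma$ is the passage in the opposite direction. Indeed, $u_1$ is a unit unless $\gamma_1=0$, and then $-u_1=-v_1$ is the arrow which becomes positive.
\item If $\gamma_i=\gamma_{i+1}$, the $i$-th wall is the root $\alpha=v_i-v_{i+1}$, and $(s_i-1)1_\gamma=(c-\alpha)\partial_\alpha$.
\item If $\gamma_i\ne\gamma_{i+1}$, then $1_\gamma s_i1_\gamma\in\Bbbk[[v]]$ and
$$1_{\sigma_i\gamma}\,s_i\,1_\gamma=\frac{u_i-u_{i+1}-c}{u_i-u_{i+1}}\,\sigma_i1_\gamma .$$
The denominator is a unit. The numerator is a unit unless $\gamma_{i+1}-\gamma_i\equiv c$. This is exactly the case in which an arrow becomes positive, and the numerator is then that arrow up to sign.
\end{itemize}
This proves the claim. So modules over the full subcategory on the objects $W\xi(\gamma)$ are the same as finite dimensional graded $H$-modules whose weights in degree $e$ lie in $\F_p^n$ and have sum $e$. The space $M_{\xi(\gamma)}$ is the part of weight $\gamma\bmod p$ and degree $|\gamma|$.

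a) The restriction of $M$ gives a graded $H$-module $M_H$, which is irreducible or zero. By (H2), the weight $\gamma\bmod p$ occurs in degree $|\gamma|$ of $z^{pd'-c\ct(\lambda')}M(S^{\lambda'})$ with multiplicity $(q^{d'}f_{\lambda'})(\xi(\gamma))$. To see this, put the entry $\frac1p(N_i+\frac{2i-1}{2n})$ in the box $\square_i$. By (H3), the right side of the formula in a) is therefore $\chi_{M_H}$.

Let $\theta$ increase to $c/p$ in Proposition \ref{expand}\,b). Every other term satisfies $pd'-c\ct(\lambda')\ge pd-c\ct(\lambda)$, and equality requires $\ct(\lambda')>\ct(\lambda)$. In that case $D^\lambda$ does not occur in $S^{\lambda'}$. So $M_H\neq0$, and $D^\lambda$ occurs in its lowest degree. Hence $M_H$ is a shift of $L(D^\lambda)$.

b) By (H2), a shift of $L(S^\lambda)$ is a module over the subcategory. Extend it by Lemma \ref{twins}\,c). All partitions of $n$ are $p$-regular, so by the proof of a) the partition in its leading term is $\lambda$. A shift of the grading makes $d=0$.
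\end{proof}

\section{A tensor product theorem}\label{tensor}

\subsection{Wheels}

In this section $\theta=a/b$ and $n=kb+r$, with $k\ge1$ and $r\ge0$. A \emph{wheel} is a coset of $\frac1b\Z/\Z$ in $\R/\Z$. A point is \emph{wheel-free} if its multiset of coordinates contains no wheel. Define
$$\iota:\R^k\times\R^r\to\R^n,\qquad\iota(\eta,\zeta)=\big((\eta_i+s/b)_{1\le i\le k,\ 0\le s<b},\ \zeta\big).$$
Put $\bar P=\Z[h,\bar v_1,\dots,\bar v_k,v_1,\dots,v_r]$, and define $\iota^*:P\to\bar P$ by
$$\hbar\mapsto bh,\qquad\kappa\mapsto ah,\qquad v_{i,s}\mapsto\bar v_i+sh,\qquad v_j\mapsto v_j .$$
Linear forms in $\bar P$ are evaluated with $h=1/b$. As $\gcd(a,b)=1$, the map $\Z[\hbar,\kappa]\to\Z[h]$ is onto. No root is sent to zero, so $\iota^*$ can be applied to entries of morphisms.

Let $W^\circ=(\frac1b\Z)^k\rtimes S_k$. The group $\bar W=W^\circ\times W_r$ embeds in $W$ so that $\iota$ and $\iota^*$ are equivariant. For $\eta,\eta'\in\R^k$, let $R^\circ(\eta',\eta)$ be the product of the forms $Nh-\bar v_i$, $N\in\Z$, which are negative at $\eta$ and nonnegative at $\eta'$.

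\begin{lemma}\label{wheel}
Let $\xi'=\iota(\eta',\zeta')$.
\begin{itemize}
\item[a)] If $\xi$ is not in the image of $\iota$, then $\iota^*R(\xi',\xi)=0$.
\item[b)] If $\xi=\iota(\eta,\zeta)$, then $\iota^*K(\xi',\xi)=R^\circ(\eta',\eta)K(\zeta',\zeta)$.
\end{itemize}
\end{lemma}

\begin{proof}
a) For $b=1$ there is no such $\xi$. For $b>1$, consider the arrows $v_{i,s'}-v_{i,s}+\kappa+N\hbar$ with $s'-s+a+Nb=0$. They are killed by $\iota^*$. For each $i$ there are $b$ of them, they form a single cycle, and their sum is the zero function on $\R^n$. Their common zero set is the image of $\iota$. So one of them is negative at $\xi$, and it divides $R(\xi',\xi)$.

b) Group the coordinates into $k$ wheels and $r$ single points. Take an ordered pair of different groups, at least one of them a wheel, with variables $y,y'\in\bar P$. The roots from the first to the second restrict to the forms $y'-y+Nh$, $N\in\Z$. Each occurs $b$ times if both groups are wheels, and once otherwise. The same is true of the arrows, so these factors cancel in $K$. Roots and arrows joining two coordinates of one wheel are constant on the image of $\iota$ and do not contribute. The arrows $N\hbar-v_{i,s}$ give $R^\circ(\eta',\eta)$, and the remaining forms give $K(\zeta',\zeta)$.
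\end{proof}

\subsection{The Frobenius functor}

Let $\cS(k)$ be the following category. Its objects are the $W^\circ$-orbits in $\R^k$. Its morphisms are the equivariant matrices, with finitely many nonzero entries in each row, such that $T(\eta',\eta)\in R^\circ(\eta',\eta)\Z[h,\bar v]$. It has a basis of matrices supported on single orbits of pairs. Put
$$\B=\cS(k)\otimes_{\Z[\hbar,\kappa]}\A_\theta(r).$$
We view morphisms of $\B$ as $\bar W$-equivariant matrices, and measure lengths and degrees after applying $\iota$. Write $\bar K=R^\circ K$. The tensor product of the two bases is triangular, so Proposition \ref{basis}\,b) holds in $\B$, with $\bar K$, $\bar P$ and $\bar W$.

For an object $O$ of $\A_\theta(n)$, the set $\iota^{-1}(O)$ is a finite union of $\bar W$-orbits. There is one for each way of splitting the multiset $O$ into $k$ wheels and $r$ further points. We regard this union as a direct sum of objects of $\B$, and define
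$$\Fr(O)=\iota^{-1}(O),\qquad\Fr(T)(\omega',\omega)=\iota^*\,T(\iota\omega',\iota\omega).$$

\begin{prop}\label{frob}
\begin{itemize}
\item[a)] $\Fr$ is a graded functor from $\A_\theta(n)$ to the additive closure of $\B$.
\item[b)] If $O$ or $O'$ contains a point $\iota(\eta,\zeta)$ with $\zeta$ wheel-free, then $\Hom(O,O')\to\Hom(\Fr O,\Fr O')$ is onto.
\end{itemize}
\end{prop}

\begin{proof}
a) By Lemma \ref{wheel}\,a) and condition (i), intermediate points outside the image of $\iota$ contribute nothing to a restricted matrix product. So $\Fr$ is multiplicative. By Proposition \ref{basis}, it remains to check that $\Fr$ sends an elementary morphism to a matrix of morphisms of $\B$. Its restriction is supported on finitely many $\bar W$-orbits of pairs $((\eta',\zeta'),(\eta,\zeta))$, and in each of them $\zeta'$ and $\zeta$ are incident. By Lemma \ref{wheel}\,b), the entry is $\bar K$ times a polynomial invariant under the stabilizer of the pair. This is a sum of tensor products of morphisms of $\cS(k)$ with elementary morphisms of $\A_\theta(r)$.

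b) Let $\bar T:\Fr O\to\Fr O'$, and let $(\omega',\omega)$ have maximal length in its support. The entry there is $\bar g\bar K$, where $\bar g$ is invariant under the stabilizer $\bar G$ of the pair. Put $\xi=\iota\omega$, $\xi'=\iota\omega'$ and $G=W_{\xi',\xi}$.

The $W$-orbit of $(\xi',\xi)$ is a multiset of $n$ points of the cylinder $\R^2/\Z(1,1)$. It consists of $k$ cosets of $\frac1b\Z(1,1)$ and a remainder of $r$ points. By the hypothesis, one projection of this multiset to $\R/\Z$ does not contain $k+1$ wheels, counted with multiplicity. So the remainder contains no coset, and the splitting is unique. Therefore the $W$-orbit of $(\xi',\xi)$ pulls back to the single $\bar W$-orbit of $(\omega',\omega)$.

Next, $\iota^*:P^G\to\bar P^{\bar G}$ is onto. To see this, change the base to $\Z[h]$ and replace each variable $v_i$ by $v_i-\lfloor b\xi_i\rfloor h$, and likewise in $\bar P$. For each point $\varsigma$ of the cylinder, the group $G$ permutes the variables lying at $\varsigma$. Let $Q_\varsigma$ be the monic polynomial with these variables as roots. The coefficients of the $Q_\varsigma$ generate the invariants. We have $\iota^*Q_\varsigma=U\cdot Q'_\varsigma$, where the roots of $U$ are the variables $\bar v_i$ of the cosets through $\varsigma$, and the roots of $Q'_\varsigma$ are the variables of the remainder at $\varsigma$. The polynomial $U$ is the same at all points of a coset, and $Q'_\varsigma=1$ at one of them. So the coefficients of $U$ are in the image. By division, so are those of every $Q'_\varsigma$. Together these generate $\bar P^{\bar G}$.

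Choose $g\in P^G$ with $\iota^*g=\bar g$. Subtracting $\Fr(T_{\xi',\xi,g})$ from $\bar T$ removes one orbit of maximal length from the support and changes only shorter pairs otherwise. The claim follows by induction.
\end{proof}

\subsection{Irreducible tensor products}

Every object of $\cS(k)$ meets the cube $(0,1/b]^k$ in one $S_k$-orbit. Restrict matrices to the cube and put $h=\bar v=0$. This operation is multiplicative: if $\eta$ and $\eta''$ are in the cube and $\eta'$ is not, then $R^\circ(\eta'',\eta')R^\circ(\eta',\eta)$ has no constant term. Every $S_k$-equivariant matrix is obtained in this way. Over $\Bbbk$ we thus get a full functor onto the category of Young permutation modules of $S_k$, whose modules are the modules over the Schur algebra $S(k,k)$ \cite{Green}.

For $\nu\vdash k$, let $V_\nu$ be the pullback to $\cS(k)$ of the irreducible module with highest weight $\nu$. For $\eta$ in the cube, we place its value at $W^\circ\eta$ in degree $b|\eta|$. This value is the weight space given by the multiplicities of the coordinates of $\eta$.

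For an $\A_\theta(r)$-module $N$, let $V_\nu*N$ be the pullback of $V_\nu\otimes N$ along $\Fr$, with degrees raised by $k(b-1)/2$. It is an $\A_\theta(n)$-module. By the description of $\Fr(O)$,
\begin{equation}\label{product}
\ch(V_\nu*N)\doteq\ell_\nu\big(Y_t:0<t\le1/b\big)\cdot\ch N,\qquad\text{where }Y_t=q^{bt}\prod_{s=0}^{b-1}X_{t+s/b}.
\end{equation}

\begin{prop}\label{irred}
If $N$ is irreducible and $N(W_r\zeta)\ne0$ for some wheel-free $\zeta$, then $V_\nu*N$ is irreducible.
\end{prop}

\begin{proof}
Choose $\eta$ with $V_\nu(W^\circ\eta)\ne0$, and put $O=W\iota(\eta,\zeta)$. As $\Bbbk$ is algebraically closed, $V_\nu\otimes N$ is irreducible over $\B$. So any nonzero vector of $(V_\nu\otimes N)(\Fr O')$ is sent by some morphism to a nonzero vector of $(V_\nu\otimes N)(\Fr O)$. That vector can in turn be sent to any vector of $(V_\nu\otimes N)(\Fr O'')$. By Proposition \ref{frob}\,b), both morphisms come from $\A_\theta(n)$.
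\end{proof}

\subsection{Characters of tensor products}

Define a linear map $\fS$ on $\Lambda$ by
$$\fS(s_\lambda)=q^{\theta\ct(\lambda)}f_\lambda=\sum_{\mathsf t}\prod_{\square\in\lambda}q^{\mathsf t(\square)}X_{\mathsf t(\square)-\theta\ct(\square)},$$
where $\mathsf t$ runs over the semistandard tableaux with positive real entries. Extend it to Laurent series in $q^{1/b}$ with coefficients in $\Lambda$ of a fixed degree.

Choose distinct $t_i\in(0,1/b]$, put $X_{t_i+s/b}=q^{-t_i}Z_i$ for all $s$, and set the other variables to zero. This turns $\fS(g)$ into
\begin{equation}\label{special}
g\big(Z_iq^{s/b}:i\ge1,\ s\ge0\big).
\end{equation}
The lowest coefficient in $q$ of this series is the lowest coefficient of $g$, evaluated at $Z$. In particular, $\fS$ is injective.

The series $\fS(s_\lambda)$ are loop Schur functions in the sense of Lam and Pylyavskyy. The next lemma is a form of their Murnaghan--Nakayama rule, which was proved by Ross \cite{Ross}. We include a short proof.

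\begin{lemma}\label{MN}
For $\ell,g\in\Lambda$ we have $\fS(\ell^{(b,q)}g)=\ell(Y_t:0<t\le1/b)\cdot\fS(g)$.
\end{lemma}

\begin{proof}
Since $Y_{t+1/b}=qY_t$, it suffices to show that $\fS(\pp_{lb}\,g)=\sum_{t>0}Y_t^l\cdot\fS(g)$. We may restrict the entries to a finite set $t_1<\dots<t_N$. Let $J$ be multiplication by $\sum_jh_j$, and let $D_t$ multiply $s_\lambda$ by $\prod_{\square\in\lambda}q^tX_{t-\theta\ct(\square)}$. By Pieri's rule, $J_t=D_tJD_t^{-1}$ adds a horizontal strip with entries $t$. So
$$\fS(g)=\langle g,\ J_{t_N}\cdots J_{t_1}1\rangle .$$
The adjoint $\pp_{lb}^\perp$ of multiplication by $\pp_{lb}$ removes ribbons of size $lb$, and these contain $l$ boxes of each content modulo $b$. Hence $\pp_{lb}^\perp D_t=Y_t^lD_t\pp_{lb}^\perp$. Also $\pp_{lb}^\perp J=J(\pp_{lb}^\perp+1)$. Therefore $\pp_{lb}^\perp J_t=J_t(\pp_{lb}^\perp+Y_t^l)$, and the claim follows from $\pp_{lb}^\perp1=0$.
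\end{proof}

We can now prove the tensor product theorem.

\begin{thm}\label{main}
Let $p$ be any prime, $n\ge1$ and $0<c<p$. Let $a/b$ be the largest reduced fraction smaller than $c/p$ with $b\le n$, and let $m=bc-ap$. Let $\lambda=\mu+b\nu$ be a $p$-regular partition of $n$, with $\mu$ $b$-restricted and $\nu\ne\emptyset$. Then $|\mu|<p$, and
$$\chi_{L_{1,c}(D^\lambda)}\doteq\chi\Big(\nabla^{-m/b}\big(\ell_\nu^{(b,z^p)}\cdot\nabla^{m/b}[L_{1,c}(S^\mu)]\big)\Big).$$
\end{thm}

\begin{proof}
Put $k=|\nu|$ and $r=|\mu|$. If $n\ge p$, then $a/b$ and $c/p$ are consecutive Farey fractions of order $n$, so $b+p>n$. Thus in all cases
\begin{equation}\label{small}
r\le n-b<p .
\end{equation}

Suppose first that $r>0$, so that $b\ge2$. The Farey interval of order $r$ used in Proposition \ref{compare} contains $I$. By part b) of that proposition, it has an irreducible module with leading term $(\mu,0)$. Let $N$ be its restriction to $\A_{a/b}(r)$, which is irreducible or zero. Letting $\theta$ decrease to $a/b$ in Proposition \ref{expand}, we get
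$$\ch N=q^{-\theta\ct(\mu)}\fS(g),\qquad g=g_0+g_1q^{1/b}+\cdots,\qquad 0\le\fS(g)\le\fS(s_\mu).$$
By \eqref{special}, every monomial of $g_0$ occurs in $s_\mu$. So $g_0$ is $s_\mu$ plus a combination of the $s_{\mu'}$ with $\mu'\lhd\mu$. Since $c-p\theta=m/b$, Proposition \ref{compare}\,a) gives
\begin{equation}\label{classmu}
[L(S^\mu)]\doteq\nabla^{-m/b}\,g|_{q=z^p}.
\end{equation}

We next find a wheel-free point at which $N$ is nonzero. As $\mu$ is $b$-restricted, there is a sequence $j_1,\dots,j_r$ which is the sequence of contents modulo $b$ of some standard tableau of shape $\mu$, and of no standard tableau of shape $\mu'\lhd\mu$. This is the ladder lemma \cite[Section 6]{LLT}, applied to the conjugate of $\mu$. Choose $0<t_1<\dots<t_r<1/b$ and put $\zeta_i=t_i-\theta j_i$. These coordinates are distinct modulo $\frac1b\Z$, so $\zeta$ is wheel-free. The coefficient of $q^{t_1+\dots+t_r}X_{W_r\zeta}$ in $\fS(g)$ is
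$$\sum_{\mu'}\langle g_0,s_{\mu'}\rangle\cdot\#\{\text{standard tableaux of shape $\mu'$ with contents }j_1,\dots,j_r\text{ modulo }b\}.$$
Only $\mu'=\mu$ contributes, so $N(W_r\zeta)\ne0$. If $r=0$, all of this holds with $N=\Bbbk$ and $g=1$.

By Proposition \ref{irred}, $V_\nu*N$ is irreducible. By Lemma \ref{twins}\,c), it is the restriction of an irreducible $\A_I(n)$-module $M$. Write $\ch M=\sum a_{\lambda',d'}q^{d'}f_{\lambda'}$. Equation \eqref{product}, Lemma \ref{MN} and the injectivity of $\fS$ give
\begin{equation}\label{classM}
\sum a_{\lambda',d'}\,q^{d'-\theta\ct(\lambda')}s_{\lambda'}\doteq\ell_\nu^{(b,q)}\,g .
\end{equation}

Again let $\theta$ decrease to $a/b$ in Proposition \ref{expand}\,b). The leading term of $M$ is then the term of largest content in the lowest coefficient of \eqref{classM}. This coefficient is $\ell_\nu(Z_1^b,Z_2^b,\dots)\,g_0(Z)$. Its highest monomial is $Z^{b\nu+\mu}$, so it is $s_\lambda$ plus a combination of the $s_{\lambda'}$ with $\lambda'\lhd\lambda$. Hence the partition in the leading term of $M$ is $\lambda$. Put $q=z^p$ in \eqref{classM} and apply $\nabla^{-m/b}$. Proposition \ref{compare}\,a) and \eqref{classmu} now give the formula.
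\end{proof}

\begin{rem}
If $c\le p/n$, then $b=1$ and the theorem gives all irreducible characters. For $n=3$ and $\lambda=(2,1)$, this character was obtained in \cite{BB} under an additional assumption on $p$. Twisting by the sign character exchanges $c$ and $p-c$, and gives a second factorization. Like Steinberg's theorem, Theorem \ref{main} says nothing about the restricted weights themselves.
\end{rem}

\section{Description of $L_{1,c}(\triv)$ for $S_n$}\label{trivsec}

For $c=0$ the module is $\Bbbk[x]/(x_1^p,\dots,x_n^p)$ \cite{Lian}. For $0<c<p$, let $(b_i,m_i,k_i)$, $1\le i\le s$, be the output of the algorithm \eqref{euclid}. Define operators
$$E_i=\nabla^{-m_i/b_i}\circ h_{k_i}^{(b_i,z^p)}\circ\nabla^{m_i/b_i},$$
where the middle factor is a multiplication operator. These are explicit, since
$$\sum_kh_k^{(b,z^p)}y^k=\exp\sum_{l\ge1}\frac{1-z^{pl}}{l}\,\pp_{lb}\,y^l,\qquad
\nabla^{-m/b}\pp_{lb}\nabla^{m/b}s_\mu=\sum_\lambda(-1)^{\mathrm{rows}(\lambda/\mu)-1}z^{-\frac mb\ct(\lambda/\mu)}s_\lambda .$$
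In the last sum $\lambda/\mu$ runs over the ribbons of size $lb$.

\begin{thm}\label{triv}
Let $p$ be any prime, $n\ge1$ and $0<c<p$. If $(n,c)\ne(p,1)$, then
$$\chi_{L_{1,c}(\triv)}\doteq\chi(E_1E_2\cdots E_s\,1),$$
and the dimension of $L_{1,c}(\triv)$ is given by \eqref{dimformula}. If $(n,c)=(p,1)$, then
$$\chi_{L_{1,c}(\triv)}=(1-z^{p^2})\,\chi\Big(\sum_{j=0}^{p-1}(-z^p)^js_{(p-j,1^j)}\Big),$$
and the Hilbert series is $(1-z^p)^{p-1}(1-z^{p^2})/(1-z)^p$.
\end{thm}

\begin{proof}
The partition $(n)$ is $p$-regular and equals $(n_2)+b_1(k_1)$, where $(n_2)$ is $b_1$-restricted. By \eqref{small} we have $(k_1-1)b_1<p$. So $k_1<p$, unless $b_1=1$ and $k_1=n=p$. The latter means that $0/1$ is the left neighbour of $c/p$ among the Farey fractions of order $p$, that is, $c=1$.

If $k_1<p$, then $\ell_{(k_1)}=h_{k_1}$. As $n_2<p$, the character formula follows from Theorem \ref{main} by induction on $n$.

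For the exceptional case, and for later use, put $N=lb$. The contents of consecutive hooks of size $N$ differ by $N$, so
\begin{equation}\label{hooks}
\nabla^{-m/b}\pp_{N}\doteq\sum_{j=0}^{N-1}(-z^{lm})^js_{(N-j,1^j)}.
\end{equation}
The corresponding Hilbert series is $(1-z^{lm})^{N-1}/(1-z)^N$. For $(n,c)=(p,1)$ we have $b=m=1$ and $\ell_{(p)}^{(1,z^p)}=(1-z^{p^2})\pp_p$. So Theorem \ref{main} gives the stated formulas.

It remains to prove \eqref{dimformula}. Put $z=e^\epsilon$, and give the monomial $\epsilon^j\pp_{l_1}\cdots\pp_{l_d}$ the order $j-d$. The series of order at least $0$ form a ring, which contains every $(1-z^{pl})\pp_{lb}$. For $g$ of degree $n$ in this ring, let $\delta(g)$ be the coefficient of $(-\epsilon\pp_1)^n$. Then $\delta$ is multiplicative and kills terms of positive order, and the Hilbert series of $\chi(g)$ has the value $n!\,\delta(g)$ at $z=1$.

By the classical cut-and-join formula, the operator $s_\lambda\mapsto\ct(\lambda)s_\lambda$ equals
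$$\frac12\sum_{i,j\ge1}\Big((i+j)\,\pp_i\pp_j\frac{\partial}{\partial\pp_{i+j}}+ij\,\pp_{i+j}\frac{\partial^2}{\partial\pp_i\,\partial\pp_j}\Big).$$
After multiplication by $\epsilon$, the first part is a derivation which preserves the order, and the second part raises the order by $2$. So modulo terms of positive order, the powers of $\nabla$ are ring automorphisms. It follows that
$$\delta(E_1\cdots E_s1)=\prod_i\delta\big(\nabla^{-m_i/b_i}h_{k_i}^{(b_i,z^p)}\big),$$
and that $\delta\circ\nabla^{-m/b}$ is multiplicative. By \eqref{hooks}, it sends $(1-z^{pl})\pp_{lb}$ to $pl\,(lm)^{lb-1}/(lb)!$. Substituting this into the generating function of the $h_k^{(b,z^p)}$ gives \eqref{dimformula}.
\end{proof}

For large $n$ the answer is controlled by the residue of $n$ modulo $p$. Behaviour of this kind was expected by Etingof and Rains; see the introduction of \cite{BB}.

\begin{cor}
Let $n\ge2p$, let $r\in\{0,\dots,p-1\}$ be congruent to $n-c^{-1}$ modulo $p$, and put $b=n-r$. Write $L_n$ for the module $L_{1,c}(\triv)$ for $S_n$. Then
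$$\chi_{L_n}\doteq(1-z^p)\,\chi\big(\nabla^{-1/b}\pp_b\nabla^{1/b}[L_r]\big),\qquad\dim L_n=p\binom nr\dim L_r .$$
\end{cor}

\begin{proof}
The fractions $a_1/b_1$ and $c/p$ are Farey neighbours of order $n$. So $m_1=b_1c-a_1p=1$ and $n-p<b_1\le n$. Hence $b_1=b$, $k_1=1$ and $n_2=r$.
\end{proof}

\begin{example}
For $p=2$ and $c=1$, the dimension of $L_{1,c}(\triv)$ is $2$ for odd $n$ and $4n$ for even $n$. For $n=3$ and $p>3$, Theorem \ref{triv} recovers the results of \cite{Lian,BB}. For $n=4$ and $p>4$ it gives the following table, in which $m=m_1$.

\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|c|c|}
\hline
$c/p$ & $m$ & $(1-z)^4\,\mathrm{Hilb}_{L_{1,c}(\triv)}(z)/(1-z^p)$ & dimension\\ \hline\hline
$(0,\frac14)$ & $c$ & $(1-z^{p+4m})^3$ & $p(p+4m)^3$\\ \hline
$(\frac14,\frac13)$ & $4c-p$ & $(1-z^m)^3$ & $pm^3$\\ \hline
$(\frac13,\frac12)$ & $3c-p$ & $(1-z^p)(1-z^{2m})^2$ & $4p^2m^2$\\ \hline
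$(\frac12,\frac23)$ & $2c-p$ & $1-3z^{2m}+2z^{3m}-z^{p+3m}(2-3z^m+z^{3m})$ & $pm^2(3p+8m)$\\ \hline
$(\frac23,\frac34)$ & $3c-2p$ & $(1-z^p)(1-z^{2m})^2$ & $4p^2m^2$\\ \hline
$(\frac34,1)$ & $4c-3p$ & $(1-z^m)^3$ & $pm^3$\\ \hline
\end{tabular}
\end{center}
\end{example}

\end{document}
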